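\documentclass[journal,10pt,twocolumn,twoside]{IEEEtran}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{corollary}[theorem]{\indent Corollary}
\newtheorem{EXAMPLE}{\indent Example}[section]
\newtheorem{definition}{\indent Definition}[section]
\newenvironment{example}{\begin{EXAMPLE}\rm}{\rm\end{EXAMPLE}}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bn}{\mathbf{n}}

\title{Trifferent Codes from Doubly-Generalized LDPC Ensembles: An Improved Lower Bound in Closed Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ternary code is trifferent if any three of its words take three different values in some coordinate. This paper proves that, for every $n$, there is a trifferent code of length $n$ with at least $n^{-3/4}(4096/2187)^{n/4}$ words. The growth constant $1.169843\ldots$ exceeds both the constant $1.15829\ldots$ of K\"orner and Marton and the recent computer-assisted constant $1.162579$ of Bhandari and Khetan. The codes are drawn from a doubly-generalized LDPC (D-GLDPC) ensemble with nonlinear local codes, for which the spectral shape of the offending triples of codewords is evaluated exactly. A conservation law between variable and check nodes makes these triples, up to a polynomial factor, no more numerous than pairs of codewords. For every alphabet size $q\ge3$, the same argument yields $(q,3)$-hash codes of rate $\frac12\log\big((q-1)^{q-1}/q^{q-2}\big)$, which exceeds the probabilistic bound by an amount that increases to $\frac12\log(3/e)$. No computer verification is needed.
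\end{abstract}

\section{Introduction}
The \emph{trifference problem} is one of the long-standing questions of zero-error information theory. It asks for the largest size $T(n)$ of a ternary code of length $n$ in which any three distinct words are pairwise different in some coordinate. Such a code is equivalent to a perfect hash family for triples \cite{FK84}, and also to a zero-error code with lists of size two for the $3/2$ channel of Elias \cite{Elias88}. Elias proved that $T(n)\le 2(3/2)^n$. This was sharpened by polynomial factors in \cite{BK25,BK26}, the latter giving $T(n)=O(n^{-1/2}(3/2)^n)$. The present work is concerned with lower bounds.

The same separation property may be imposed over an alphabet of size $q\ge3$, and a code having it is called a $(q,3)$-hash code. Let $R_q$ denote the largest asymptotic rate of such codes, in nats. Choosing words independently and deleting one word from each offending triple gives the probabilistic bound
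\begin{equation}\label{eq:prob}
R_q\ \ge\ B_q:=\frac12\log\frac{q^2}{3q-2}\; .
\end{equation}
In 1988, K\"orner and Marton \cite{KM88} concatenated a random $(9,3)$-hash code with the ternary tetracode. They obtained $R_3\ge\frac14\log\frac95$, which corresponds to the growth constant $(9/5)^{1/4}=1.15829\ldots$ for $T(n)$.

This constant stood until 2026. It was matched by linear codes in \cite{BDGP24}, and a factor of order $\sqrt n$ was gained in \cite{HSG26}. Improvements of the probabilistic bound for perfect hashing of more than three words may be found in \cite{XY,LS26}. Two recent works have raised the constant itself. Yuan and Zhu \cite{YZ26} proved that $R_q>B_q+1/250000$ for all $q\ge4$, and applied the case $q=9$ to the trifference problem. Bhandari and Khetan \cite{BK26} proved that $T(n)=\Omega(1.162579^n)$, which to our knowledge is the best previous bound. They use a random system of overlapping local constraints, in which each position is read two or three times, followed by thinning and by deletion of close pairs and offending triples. Their estimates are verified by computer.

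Codes defined by random local constraints have been studied extensively under the name of low-density parity-check (LDPC) codes and their generalizations. In a doubly-generalized LDPC (D-GLDPC) code \cite{WF06}, an arbitrary local code is placed at each check node (CN) and an arbitrary encoder at each variable node (VN). Flanagan, Paolini, Chiani and Fossorier \cite{FPCF13}, extending \cite{DRU06}, showed how the spectral shape of such an ensemble follows from its local enumerators. One counts the edge assignments accepted by the VNs, counts those accepted by the CNs, and divides the product by the number of all assignments of the same weight.

In this paper, this method is applied to \emph{triples} of codewords, in an ensemble whose local code at every node is the set of binary words of length $q$ and weight one. With
\begin{equation}\label{eq:sigma}
\sigma_q:=\frac{(q-1)^{q-1}}{q^{q-2}}\; ,
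\end{equation}
it is proved that $R_q\ge\frac12\log\sigma_q$ for every $q\ge3$, and that for every $n\ge1$
\begin{equation}\label{eq:intro}
T(n)\ \ge\ n^{-3/4}\,\tau^n ,\qquad \tau:=\tfrac89\,3^{1/4}=1.169843\ldots
\end{equation}
The gain in rate over K\"orner and Marton is about $2.7$ times that of \cite{BK26}. For $q\ge4$, the gain over \eqref{eq:prob} is at least $0.0266$ nats. These are lower bounds only, and the exact value of $R_3$ is not determined here.

The reason for the improvement is as follows. In an offending triple, each coordinate where the words disagree has one ``odd word out''. Among unconstrained words the odd one may be chosen freely, which contributes a factor $3$ per coordinate. In the proposed ensemble, the number of CNs at which the three words are pairwise different always equals the corresponding number of VNs. When this number is zero, the identity of the odd word is forced to propagate along cycles of the Tanner graph, and the exponential factor collapses to a polynomial one.

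Several ingredients are due to others. The concatenation step is that of \cite{KM88}, and the general plan of combining local constraints with thinning and deletion is already present in \cite{BK26}. The codewords of our ensemble are the perfect matchings of a regular bipartite graph. The constant $\sigma_q$ is familiar in that setting \cite{SV80,Sch98}, as are the first two moments of the number of perfect matchings \cite{BM86}. The contribution of this paper is the choice of these words for hashing, together with the exact enumeration of their offending triples.

Section~\ref{sec:prelim} introduces the ensemble and the notation. Section~\ref{sec:main} states the spectral shape and deduces the lower bounds from it. Section~\ref{sec:fixed} treats a fixed Tanner graph, and shows that any sequence of graphs with growing girth achieves the same rate. Sections~\ref{sec:proof} and~\ref{sec:lemmas} contain the deferred proofs. Examples are given in Section~\ref{sec:examples}, and concluding remarks in Section~\ref{sec:conclusion}.

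\section{Preliminaries and Notation}\label{sec:prelim}
Throughout, $q\ge3$ and $n\ge1$ are integers, $d:=q-1$, and $[q]:=\{1,\ldots,q\}$. Logarithms are natural, and $0\log0=0$.

An ordered triple $(x^{(1)},x^{(2)},x^{(3)})$ of words in $[q]^n$, not necessarily distinct, is \emph{separated} if its three symbols are pairwise different in some coordinate. Otherwise it is \emph{unseparated}. A \emph{$(q,3)$-hash code} is a subset of $[q]^n$ in which every triple of distinct words is separated. The largest size of such a code is denoted by $H_q(n)$, so that $T(n)=H_3(n)$ and $R_q=\limsup_n n^{-1}\log H_q(n)$.

The ensemble $\cM_n$ has $n$ VNs and $n$ CNs. Every node has $q$ sockets, numbered by $[q]$. The Tanner graph is formed by joining the $qn$ VN sockets to the $qn$ CN sockets through a uniformly random bijection, with parallel edges allowed. The local rules are the following.
\begin{itemize}
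\item A VN encodes its input symbol $a\in[q]$ by placing a $1$ on socket $a$ and a $0$ on each of its other sockets.
\item A CN is satisfied if exactly one of its $q$ edges carries a $1$.
\end{itemize}
A word $x\in[q]^n$ is a \emph{codeword} if all CNs are satisfied when VN $i$ has input $x_i$ for each $i$. The set of codewords is denoted by $\cC$. In contrast to \cite{FPCF13}, the local codes are nonlinear, so the enumeration below is carried out from first principles.

The \emph{type} of an ordered triple of words is the vector $\bn=(n_0,n_1,n_2,n_3,n_4)$ defined as follows. The three words agree in $n_0$ coordinates. For $j\in\{1,2,3\}$, there are $n_j$ coordinates in which $x^{(j)}$ differs from the other two words and those two agree. In the remaining $n_4$ coordinates the words are pairwise different. We write $w:=n_1+n_2+n_3$. A triple is unseparated if and only if $n_4=0$.

For $w\le n$, let $U_{n_1,n_2,n_3}$ be the number of triples in $\cC^3$ of type $(n-w,n_1,n_2,n_3,0)$. Let $U$ be the total number of unseparated triples in $\cC^3$, and let $K:=|\cC|$. Note that $U_{0,0,0}=K$, and that $U_{w,0,0}$ is the number of ordered pairs of codewords at Hamming distance $w$. Expectation over $\cM_n$ is denoted by $\E$.

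\section{Spectral Shape of Unseparated Triples and Lower Bounds}\label{sec:main}
All of the bounds in this section rest on the following enumeration, which is proved in Section~\ref{sec:proof}.

\medskip
\begin{theorem}\label{thm:shape}
In the ensemble $\cM_n$,
\begin{equation}\label{eq:mu}
\mu:=\E[K]=q^{2n}\Big/\binom{qn}{n}\; .
\end{equation}
The average $\E[U_{n_1,n_2,n_3}]$ depends on $(n_1,n_2,n_3)$ only through the sum $w$, and is equal to
\begin{equation}\label{eq:Pw}
P_w:=\mu\, d^{2w}\binom{dn-w}{n-w}\Big/\binom{dn}{n}\; .
\end{equation}
If $w/n\to\alpha\in[0,1]$, then $n^{-1}\log P_w$ tends to the spectral shape
\begin{multline}\label{eq:G}
G(\alpha)=(2-q)\log q+2\alpha\log d\\
+(d-\alpha)\log(d-\alpha)-(1-\alpha)\log(1-\alpha)\; .
\end{multline}
\end{theorem}

\medskip
Thus, on average, the unseparated triples of any one type are exactly as numerous as the pairs of codewords at distance $w$. Differentiation gives
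\[
G'(\alpha)=\log\frac{d^2(1-\alpha)}{d-\alpha}\; ,
\]
which is decreasing and vanishes at $\alpha=d/q$. Hence $G$ has its maximum $G(d/q)=2\log\sigma_q$ at this point, while $G(0)=\log\sigma_q$. In other words, there are about $\sigma_q^n$ codewords and only about $\sigma_q^{2n}$ unseparated triples. The next lemma is a finite-length form of this statement.

\medskip
\begin{lemma}\label{lem:moments}
For all $q\ge3$ and $n\ge1$,
\[
\mu\ge2\sqrt n\,\sigma_q^n\qquad\text{and}\qquad \E[U]\le4n^2\mu^2\; .
\]
\end{lemma}
\begin{IEEEproof}
Applying the upper bound of Lemma~\ref{lem:binom} with $r=q$ in \eqref{eq:mu} yields
\begin{equation}\label{eq:mulower}
\mu\ge\sqrt{2\pi nd/q}\;\sigma_q^n\; .
\end{equation}
Since $2\pi d/q\ge4\pi/3>4$, the first inequality follows.

Next, substitute $j=n-w$ in \eqref{eq:Pw} and extend the sum to all $j\ge0$. The identity $\sum_{j\ge0}\binom{a+j}{j}z^j=(1-z)^{-a-1}$, with $a=(d-1)n$ and $z=d^{-2}$, gives
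\begin{align*}
\frac1\mu\sum_{w=0}^nP_w
&=\frac{d^{2n}}{\binom{dn}{n}}\sum_{j=0}^n\binom{(d-1)n+j}{j}d^{-2j}\\
&\le\frac{d^{2n}}{\binom{dn}{n}}\left(\frac{d^2}{d^2-1}\right)^{(d-1)n+1} .
\end{align*}
We now use the lower bound of Lemma~\ref{lem:binom} with $r=d\ge2$, together with
\[
d^2\left(\frac{d^2}{d^2-1}\right)^{d-1}\frac{(d-1)^{d-1}}{d^d}=\frac{d^d}{(d+1)^{d-1}}=\sigma_q\; .
\]
This leads to
\begin{align*}
\frac1\mu\sum_{w=0}^nP_w
&\le\frac{d^2}{d^2-1}\sqrt{\frac{8n(d-1)}{d}}\;\sigma_q^n\\
&\stackrel{\mathrm{(a)}}{\le}\frac{2}{\sqrt\pi}\,\frac{d}{\sqrt{d^2-1}}\;\mu
\ \stackrel{\mathrm{(b)}}{\le}\ \frac{4}{\sqrt{3\pi}}\,\mu\ <\ \frac43\,\mu\; ,
\end{align*}
where (a) uses \eqref{eq:mulower} and (b) uses $d\ge2$.

Finally, there are $\binom{w+2}{2}$ vectors $(n_1,n_2,n_3)$ with sum $w$, and $\binom{w+2}{2}\le\binom{n+2}{2}\le3n^2$. By Theorem~\ref{thm:shape},
\begin{equation}\label{eq:EU}
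\E[U]=\sum_{w=0}^n\binom{w+2}{2}P_w\le3n^2\cdot\frac43\,\mu^2\; ,
\end{equation}
as required.
\end{IEEEproof}

\medskip
We can now prove the main result.

\medskip
\begin{theorem}\label{thm:main}
For all $q\ge3$ and $n\ge1$,
\begin{equation}\label{eq:main}
H_q(n)\ \ge\ \frac23\,n^{-3/4}\,\sigma_q^{n/2}\; .
\end{equation}
In particular, $R_q\ge\frac12\log\sigma_q$.
\end{theorem}
\begin{IEEEproof}
Let $p=1/(n\sqrt{2\mu})$. Since $\sigma_q>1$, Lemma~\ref{lem:moments} gives $\mu\ge2$, and so $p\le1$. The same lemma gives
\[
\frac{p^3\,\E[U]}{6}\le\frac23\,p^3n^2\mu^2=\frac{p\mu}{3}\; .
\]
By Lemma~\ref{lem:deletion}, some code of the ensemble therefore contains a $(q,3)$-hash code of size at least
\[
\frac23\,p\mu=\frac{\sqrt{2\mu}}{3n}\ge\frac{2\,n^{1/4}\sigma_q^{n/2}}{3n}\; .
\]
This is \eqref{eq:main}.
\end{IEEEproof}

\medskip
\begin{corollary}\label{cor:trif}
Let $\tau=\frac89\,3^{1/4}=(4096/2187)^{1/4}$. For every $n\ge1$,
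\[
T(n)\ \ge\ n^{-3/4}\,\tau^n\; .
\]
Consequently, the zero-error capacity of the $3/2$ channel with lists of size two is at least $3-\frac74\log_23=0.226315\ldots$ bits.
\end{corollary}
\begin{IEEEproof}
For $n\le3$ we have $T(n)\ge3>\tau^3$. For $n\ge4$, put $m=\lfloor n/4\rfloor$. Appending constant coordinates shows that $T(n)\ge T(4m)$, and Lemma~\ref{lem:tetra} gives $T(4m)\ge H_9(m)$. Since $\sigma_9^{1/2}=8^4/3^7=\tau^4$, Theorem~\ref{thm:main} yields
\[
T(n)\ge\frac23\,m^{-3/4}\tau^{4m}\ge\frac{4\sqrt2}{3\tau^3}\,n^{-3/4}\tau^n\; .
\]
The constant factor exceeds one, because $\tau^3<\tau^4<1.88<4\sqrt2/3$.
\end{IEEEproof}

\medskip
The comparison with the probabilistic bound is as follows. Its proof is given in Appendix~\ref{app:gap}.

\medskip
\begin{corollary}\label{cor:gap}
For every $q\ge3$ we have $R_q\ge B_q+\Delta_q$, where
\begin{equation}\label{eq:gap}
\Delta_q:=\frac12\log\left[\Big(1-\frac1q\Big)^{q-1}\Big(3-\frac2q\Big)\right] .
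\end{equation}
The sequence $\Delta_q$ increases strictly from $\Delta_3=\frac12\log\frac{28}{27}$ to the limit $\frac12\log\frac3e$. In particular, $\Delta_q\ge\frac12\log\frac{135}{128}>0.0266$ for all $q\ge4$.
\end{corollary}

\section{Unseparated Triples on a Fixed Tanner Graph}\label{sec:fixed}
This section explains Theorem~\ref{thm:shape} in terms of a single graph, and gives a second proof of the bound on $R_q$. Its two lemmas are proved in Section~\ref{sec:lemmas}.

Fix a Tanner graph in $\cM_n$, and identify each codeword with the set of edges on which it places a $1$. The codewords are then exactly the perfect matchings of the graph. The symmetric difference of two perfect matchings $u$ and $v$ is a union of vertex-disjoint cycles, where two parallel edges count as a cycle. Let $c(u,v)$ be the number of these cycles.

\medskip
\begin{lemma}\label{lem:cycles}
For every Tanner graph in $\cM_n$,
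\begin{equation}\label{eq:cycles}
U=\sum_{(u,v)\in\cC^2}3^{c(u,v)}\; .
\end{equation}
\end{lemma}

\medskip
When there are few cycles, \eqref{eq:cycles} is close to the least value that is possible for any set of words.

\medskip
\begin{lemma}\label{lem:trivial}
Any set of $K$ words in $[q]^n$ has at least $3K^2-2K$ unseparated ordered triples.
\end{lemma}

\medskip
Among $K$ independent uniform words, the expected number of unseparated triples is about $3K^2+K^3e^{-2nB_q}$. This stays of order $K^2$ only while $K$ is at most about $e^{2nB_q}$. Perfect matchings keep the count near $K^2$ at the exponentially larger size $\sigma_q^n$.

We shall use the theorem of Schrijver \cite{Sch98} that every $q$-regular bipartite graph with $n$ vertices on each side has at least $\sigma_q^n$ perfect matchings.

\medskip
\begin{theorem}\label{thm:girth}
If the Tanner graph has girth at least $g$, then $\cC$ contains a $(q,3)$-hash code of size at least $\frac56\,3^{-n/g}\sigma_q^{n/2}$.
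\end{theorem}
\begin{IEEEproof}
The graph has $2n$ vertices, so $c(u,v)\le2n/g$ for all $u,v$. By Lemma~\ref{lem:cycles}, $U\le3^{2n/g}K^2$. Apply Lemma~\ref{lem:deletion} to the fixed set $\cC$ with $p=3^{-n/g}K^{-1/2}\le1$. The resulting hash code has size at least $\frac56pK=\frac56\,3^{-n/g}\sqrt K$, and $K\ge\sigma_q^n$ by Schrijver's theorem.
\end{IEEEproof}

\medskip
There exist $q$-regular graphs of arbitrarily large girth \cite{ES63}, and passing to the bipartite double cover does not decrease the girth. Hence Theorem~\ref{thm:girth} again gives $R_q\ge\frac12\log\sigma_q$. The proof of Theorem~\ref{thm:main} does not depend on either of these cited results.

\section{Proof of Theorem~\ref{thm:shape}}\label{sec:proof}
We follow the counting scheme of \cite{DRU06,FPCF13}, with three bits on each edge in place of one.

\medskip
\begin{definition}
A \emph{triple assignment} on the CN sockets gives each of them a label in $\{0,1\}^3$. It is \emph{check-valid} if, for each $j\in\{1,2,3\}$, every CN has exactly one socket whose label has $j$th bit equal to $1$. Its \emph{composition} is the list of the multiplicities of the eight labels.
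\end{definition}
\medskip

A triple of words labels the VN sockets in the same way, the $j$th bit being produced by the encoding of $x^{(j)}$. The Tanner graph carries these labels to the CN sockets. The three words are all codewords if and only if the resulting triple assignment is check-valid.

\subsection{Number of Check-Valid Triple Assignments}
Let $e_j\in\{0,1\}^3$ be the $j$th unit vector and $\bar e_j$ its complement. Consider a triple of words of type $\bn$. A coordinate counted by $n_0$ produces one label $111$. A coordinate counted by $n_j$, $j\in\{1,2,3\}$, produces one label $e_j$ and one label $\bar e_j$. A coordinate counted by $n_4$ produces one each of $e_1$, $e_2$ and $e_3$. All other sockets are labeled $000$. The composition is therefore
\begin{equation}\label{eq:comp}
\begin{array}{c|c}
\text{label}&\text{multiplicity}\\ \hline
111&n_0\\
\bar e_j&n_j\\
e_j&n_j+n_4\\
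000&qn-n_0-2w-3n_4 .
\end{array}
\end{equation}

Mark the labels $111$, $\bar e_j$ and $e_j$ by the indeterminates $t_0$, $t_j$ and $s_j$, respectively. A valid labeling of one CN is an ordered choice of three of its sockets, with repetition allowed. The local enumerator of a CN is thus
\begin{multline}\label{eq:local}
A=q\,t_0+qd\,(s_1t_1+s_2t_2+s_3t_3)\\
+qd(d-1)\,s_1s_2s_3\; .
\end{multline}
The number of check-valid triple assignments of composition \eqref{eq:comp} is the coefficient in $A^n$ of
\begin{equation}\label{eq:monomial}
t_0^{n_0}\prod_{j=1}^3t_j^{n_j}s_j^{n_j+n_4}\; .
\end{equation}

For general local codes, many distributions of local patterns contribute to such a coefficient, and the dominant one is located by a saddle-point system as in \cite{FPCF13}. Here only one distribution contributes. Suppose that a term of $A^n$ uses the five monomials of \eqref{eq:local}, in the order written, $k_0,k_1,k_2,k_3,k_4$ times. Comparing the exponents of $t_0,\ldots,t_3$ with \eqref{eq:monomial} gives $k_j=n_j$ for $0\le j\le3$. Since both vectors sum to $n$, also $k_4=n_4$. This is the conservation law mentioned in the Introduction. The required coefficient is therefore
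\begin{equation}\label{eq:W}
W(\bn):=\frac{n!}{n_0!\,n_1!\,n_2!\,n_3!\,n_4!}\;q^n\,d^{\,w+n_4}(d-1)^{n_4}\; .
\end{equation}

\subsection{Closed-Form Solution for the Growth Rate}
The number of triples of words in $[q]^n$ of type $\bn$ is also $W(\bn)$. Indeed, one first chooses the class of each coordinate. There are then $q$ choices of symbols in a coordinate of class $0$, $qd$ choices in one of class $1$, $2$ or $3$, and $qd(d-1)$ choices in one of class $4$.

Fix such a triple. The bijection between sockets is uniform, so the induced triple assignment is uniform among all those of composition \eqref{eq:comp}. Let $D(\bn)$ denote their number. The triple lies in $\cC^3$ with probability $W(\bn)/D(\bn)$, and the expected number of codeword triples of type $\bn$ is $W(\bn)^2/D(\bn)$.

Now take $n_4=0$, so that $n_0=n-w$ and the label $000$ has multiplicity $dn-w$. Then
\begin{align*}
W(\bn)&=\frac{n!\;q^nd^{\,w}}{(n-w)!\;n_1!\,n_2!\,n_3!}\; ,\\
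D(\bn)&=\frac{(qn)!}{(n-w)!\,(n_1!\,n_2!\,n_3!)^2\,(dn-w)!}\; .
\end{align*}
The factor $(n_1!\,n_2!\,n_3!)^2$ cancels in $W(\bn)^2/D(\bn)$, leaving
\begin{equation}\label{eq:exact}
\E[U_{n_1,n_2,n_3}]=\frac{(n!)^2\,q^{2n}\,d^{2w}\,(dn-w)!}{(n-w)!\,(qn)!}\; .
\end{equation}
Setting $w=0$ gives \eqref{eq:mu}. Dividing \eqref{eq:exact} by \eqref{eq:mu} gives
\[
d^{2w}\,\frac{n!\,(dn-w)!}{(n-w)!\,(dn)!}=d^{2w}\binom{dn-w}{n-w}\Big/\binom{dn}{n}\; ,
\]
which proves \eqref{eq:Pw}.

Finally, insert $\log k!=k\log k-k+O(\log(k+2))$ in \eqref{eq:exact}. Because $2n+(dn-w)=(n-w)+qn$, the terms in $n\log n$ cancel, and so do the terms arising from $-k$. After division by $n$, the remaining terms converge to \eqref{eq:G}. \hfill\IEEEQED

\section{Proofs of Lemmas in Section~\ref{sec:fixed}}\label{sec:lemmas}
\emph{Proof of Lemma~\ref{lem:cycles}}: We construct a bijection between the unseparated triples in $\cC^3$ and the pairs $(u,v)\in\cC^2$ whose cycles are colored with the colors $1,2,3$.

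Take an unseparated triple. Call an edge \emph{single}, \emph{double} or \emph{triple} according to the number of the three matchings that contain it, and ignore the unused edges. Every vertex is incident with one triple edge, or with one double and one single edge, or with three single edges. The last case does not occur at a VN. Counting at the VNs therefore shows that single and double edges are equal in number. Counting at the CNs then shows that the last case does not occur at a CN either.

Let $u$ consist of the triple and double edges, and let $v$ consist of the triple and single edges. Both are perfect matchings, and their symmetric difference consists of the single and double edges. Color a single edge by the index of the word that contains it, and a double edge by the index of the word that omits it. At any vertex, the word that omits the double edge is the one that uses the single edge. Hence the color is constant on each cycle.

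Conversely, given $(u,v)$ and a coloring of its cycles, let $x^{(j)}$ follow $v$ on the cycles of color $j$, and follow $u$ elsewhere. Each $x^{(j)}$ is a perfect matching. At every VN at least two of the three use the edge of $u$, so the triple is unseparated. The two constructions are inverse to each other, which proves \eqref{eq:cycles}. \hfill\IEEEQED

\medskip
\emph{Proof of Lemma~\ref{lem:trivial}}: A triple with a repeated word is unseparated, and there are $K^3-K(K-1)(K-2)=3K^2-2K$ such triples. \hfill\IEEEQED

\section{Examples}\label{sec:examples}
In this section the enumeration is checked on a small ensemble, and the bounds are evaluated numerically.

\begin{example}[A direct check]
Let $q=3$ and $n=2$. With probability $2(3!)^2/6!=1/10$, each VN is joined to a single CN by three parallel edges. In that case $K=9$ and $U=21^2=441$. Otherwise, after renaming symbols, $\cC=\{1,2\}^2\cup\{(3,3)\}$, for which $K=5$ and $U=64+12+12+1=89$. Hence $\E[K]=5.4$ and $\E[U]=124.2$. Theorem~\ref{thm:shape} gives $(P_0,P_1,P_2)=(5.4,\,10.8,\,14.4)$, and indeed $P_0+3P_1+6P_2=124.2$.
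\end{example}

\begin{table}[!t]
\caption{Lower bounds on the growth constant of $T(n)$ (values truncated).}\label{tab:trif}
\begin{center}
\begin{tabular}{lll}
\hline\hline
Construction & Constant & Rate (bits)\\
\hline
Independent words & $1.1338$ & $0.1812$\\
K\"orner--Marton \cite{KM88} & $1.1582$ & $0.2119$\\
Bhandari--Khetan \cite{BK26} & $1.1625$ & $0.2173$\\
Corollary~\ref{cor:trif} & $1.1698$ & $0.2263$\\
\hline\hline
\end{tabular}
\end{center}
\end{table}

\begin{table}[!t]
\caption{Lower bounds on $R_q$ in nats, before any concatenation (values rounded).}\label{tab:q}
\begin{center}
\begin{tabular}{llll}
\hline\hline
$q$ & $B_q$ & $\frac12\log\sigma_q$ & $\Delta_q$\\
\hline
$3$ & $0.1257$ & $0.1438$ & $0.0182$\\
$4$ & $0.2350$ & $0.2616$ & $0.0266$\\
$5$ & $0.3270$ & $0.3584$ & $0.0315$\\
$9$ & $0.5878$ & $0.6275$ & $0.0397$\\
$16$ & $0.8583$ & $0.9023$ & $0.0440$\\
\hline\hline
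\end{tabular}
\end{center}
\end{table}

\begin{example}[Numerical values]
Table~\ref{tab:trif} compares Corollary~\ref{cor:trif} with earlier bounds for the trifference problem, and Table~\ref{tab:q} lists the bounds for several alphabet sizes. In the language of hashing, every triple of an $M$-element set is separated by some member of a suitable family of at most $(4.419+o(1))\log_2M$ ternary functions. The corresponding coefficients from \cite{KM88} and \cite{BK26} are about $4.717$ and $4.601$.
\end{example}

\begin{example}[Short cycles]
The girth condition in Theorem~\ref{thm:girth} matters. Take $q=9$ and let the Tanner graph consist of $m$ disjoint copies of the complete bipartite graph $K_{9,9}$, so that a codeword is a list of $m$ permutations. By Lemma~\ref{lem:cycles}, $K=(9!)^m$ and $U=K^2\theta^m$. Here $\theta$ is the average of $3^c$ over the permutations of nine points, $c$ being the number of cycles of length at least two. Thus $\theta$ is the coefficient of $z^9$ in $e^{-2z}(1-z)^{-3}$, namely $10.4208\ldots$\,. Deletion followed by concatenation gives the growth constant $(9!/\theta)^{1/72}\approx1.1563$, which is below that of K\"orner and Marton. This graph has more codewords than a graph of large girth, but its short cycles may be colored in exponentially many ways.
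\end{example}

\section{Conclusion}\label{sec:conclusion}
The unseparated triples of a D-GLDPC ensemble with weight-one local codes have been enumerated exactly. Their spectral shape was found to coincide with that of pairs of codewords. This yields $(q,3)$-hash codes of rate $\frac12\log\big((q-1)^{q-1}/q^{q-2}\big)$ for every $q\ge3$, and raises the lower bound on the growth constant of trifferent codes from $1.162579$ to $\frac89\,3^{1/4}=1.169843\ldots$\,. The same rate is obtained from any sequence of regular Tanner graphs with growing girth. Whether other local codes give a larger constant, and what the true constant is, remain open.

\appendices
\section{Some Useful Lemmas}
The first lemma is a special case of \cite[Ch.~10, Lemma~7]{MS77}.

\medskip
\begin{lemma}\label{lem:binom}
For all integers $r\ge2$ and $n\ge1$, with $\rho=r^r/(r-1)^{r-1}$,
\[
\sqrt{\frac{r}{8n(r-1)}}\;\rho^n\le\binom{rn}{n}\le\sqrt{\frac{r}{2\pi n(r-1)}}\;\rho^n\; .
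\]
\end{lemma}

\medskip
The second is the standard deletion argument.

\medskip
\begin{lemma}\label{lem:deletion}
Let $\cC$ be a random, or fixed, subset of $[q]^n$ with $K$ words and $U$ unseparated ordered triples. For any $p\in[0,1]$, some realization of $\cC$ contains a $(q,3)$-hash code of size at least $p\,\E[K]-p^3\,\E[U]/6$.
\end{lemma}
\begin{IEEEproof}
Retain each word of $\cC$ independently with probability $p$. There are at most $U/6$ unseparated sets of three distinct words, and each is retained entirely with probability $p^3$. Remove one word from every such retained set. What remains is a $(q,3)$-hash code whose expected size is at least the stated quantity.
\end{IEEEproof}

\medskip
The third is due to K\"orner and Marton \cite{KM88}.

\medskip
\begin{lemma}\label{lem:tetra}
For every $m\ge1$, $T(4m)\ge H_9(m)$.
\end{lemma}
\begin{IEEEproof}
The tetracode is $\{(a,b,a+b,a-b):a,b\in\mathbb{F}_3\}$. Any two of its four coordinates determine $(a,b)$, so two distinct words agree in at most one coordinate. Three distinct words therefore have a coincidence in at most three coordinates, and are separated in a remaining one.

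Replace the nine symbols of a $(9,3)$-hash code of length $m$ by the nine words of the tetracode. Any three distinct words then contain three distinct tetracode words in some block, and so are separated.
\end{IEEEproof}

\section{Comparison with the Probabilistic Bound}\label{app:gap}
This appendix proves Corollary~\ref{cor:gap}. Subtracting \eqref{eq:prob} from $\frac12\log\sigma_q$ gives \eqref{eq:gap}. With $t=1/q\in(0,1/3]$, we have $2\Delta_q=f(t)$, where
\begin{align*}
f(t)&=\Big(\frac1t-1\Big)\log(1-t)+\log(3-2t)\\
&=-1+\sum_{j\ge1}\frac{t^j}{j(j+1)}+\log(3-2t)\; .
\end{align*}
For $0<t\le1/3$,
\[
\sum_{j\ge1}\frac{t^{j-1}}{j+1}\le\frac12+\frac{t}{3(1-t)}\le\frac23<\frac{2}{3-2t}\; ,
\]
and so $f'(t)<0$. Hence $\Delta_q$ is strictly increasing in $q$, with limit $\frac12(\log3-1)$. The values for $q=3$ and $q=4$ follow by substitution in \eqref{eq:gap}.

\end{document}
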